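\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cT}{\mathcal T}
\newcommand{\bT}{\bar{\mathcal T}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On the minimalist conjecture for elliptic curves over Kummer extensions of $\Q$}
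\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$, let $p$ be an odd prime, and let $m$ be a positive integer which is not a $p$-th power. The Kummer, or false Tate curve, tower attached to $m$ is made up of the fields
$$
K_n=\Q(\mu_{p^n}),\qquad L_n=\Q(m^{1/p^n}),\qquad F_n=K_nL_n .
$$
For a number field $L$, write $s(E/L)$ for the $\Z_p$-corank of the $p^\infty$-Selmer group of $E$ over $L$. It is an upper bound for the rank of $E(L)$, with equality when the $p$-primary part of the Tate-Shafarevich group is finite. The permutation representation of $L_n$ is the sum of that of $L_{n-1}$ and one irreducible self-dual representation $\rho_n$, of dimension $p^{n-1}(p-1)$. If the root number $w(E,\rho_n)$ is $-1$, the corank has to increase from $L_{n-1}$ to $L_n$ (see \cite{Do}, \cite{DD}). The minimalist conjecture, which is the analogue for this family of Goldfeld's conjecture on quadratic twists, predicts that for almost all $m$ there is no other growth. Here and below, ``almost all'' means outside a set of natural density zero.

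For ordinary $p$, Iwasawa theory bounds the growth in the tower in terms of the rank of a certain Iwasawa module, and determines it when that rank is $0$ or $1$ (see \cite{HV}, \cite{CFKS}, \cite{DT}). However, a positive proportion of all primes raise this rank when they divide $m$, so the exact results concern a set of $m$ of density zero. For curves with a $3$-isogeny, Shnidman and Weiss \cite{SW} bounded the average growth of the rank over pure fields of degree $2\cdot3^n$, and for many such curves they found a positive proportion of pure sextic fields with no new points. Density one results are known for twists by characters of prime order, through the work of Smith \cite{S2}. They do not apply here, because the Kummer characters of rational integers have density zero among the characters of $K_n$ of the same order. The same difficulty arises for the cubic twists of a curve with $j=0$, whose $3$-Selmer groups are studied in \cite{KS}. As far as we know, the conjecture has not been proved for any curve without complex multiplication, even for pure cubic fields.

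We shall prove it under the assumptions that $[\Q(E[p]):\Q(\mu_p)]$ is even, and that $E$ does not have complex multiplication by an order of $\Q(\sqrt{-p})$. Put $\delta_j=(1-w(E,\rho_j))/2$. We show (see Corollary \ref{ell}) that, for every fixed $n\geq1$ and almost all $m$,
\begin{equation}\label{main}
\begin{aligned}
s(E/L_n)&=s(E/\Q)+\sum_{j=1}^n\delta_j,\\
s(E/F_n)&=s(E/K_n)+\sum_{j=1}^np^{j-1}(p-1)\delta_j .
\end{aligned}
\end{equation}
In particular, the Mordell-Weil rank goes up by at most one over almost all pure fields of degree $p$. Nothing is assumed about the rank of $E$ or its reduction at $p$, and $E[p]$ may be reducible. For a given curve the two assumptions hold for all but finitely many $p$. For $p=3$ they say that $j(E)\ne0$ and that $E$ has no point of order $3$ over $\Q(\sqrt{-3})$. We do not treat the curves for which $[\Q(E[p]):\Q(\mu_p)]$ is odd. The proof applies equally to abelian varieties (Theorem \ref{ab}) and to Bloch-Kato Selmer groups (Theorem \ref{gen}). The finiteness of Tate-Shafarevich groups has recently been announced by OpenAI (see \cite{Ge}). We do not use it, but it turns \eqref{main} into a pair of formulae for Mordell-Weil ranks.

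The proof varies a bounded number of the prime factors of $m$, and compares the twists at the $2^k$ vertices of a cube. The idea that a higher descent pairing, summed over such a cube, is governed by a Frobenius element is due to Smith \cite{S2}. For a single prime, formulae of this kind are in \cite{S1} and \cite{Mo}. We combine this idea with a congruence for sums over a cube of twists, of the kind used for $L$-values in \cite{CKLZ} and \cite{KN}, which we apply to a matrix presenting the Selmer group. The primes which we vary are silent in the sense of Mazur and Rubin \cite{MR2}, and the one deep analytic input is the Chebotarev theorem for almost all fields of Lemke Oliver and Smith \cite{LS}. Two devices of \S2 make the method work in the Kummer tower. We let the Selmer classes choose the lattice, and we rescale this lattice so that the non-abelian twist becomes a small deformation of a representation of $\Gal(\bar\Q/\Q)$.

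\section{The choice of a lattice}

Let $G=\Gal(\bar\Q/\Q)$, with $\bar\Q\subset\mathbb C$. We write $G_v$ for a decomposition group at $v$, and $G_\Sigma$ for the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$ and $\infty$. Let $\omega$ be the cyclotomic character modulo $p$, and put $[g,h]=ghg^{-1}h^{-1}$. Fix a generator of $\Z_p(1)$, and use it to identify every Tate twist of a module with the module itself, as a group. For a positive rational number $a$, let $\kappa_a:G\to\Z_p(1)$ be the Kummer cocycle defined by the real $p$-power roots of $a$. Thus $\kappa_{ab}=\kappa_a+\kappa_b$.

Let $V$ be a representation of $G$ over $\Q_p$, which is de Rham at $p$ and unramified outside a finite set of primes $S_0$ containing $p$. We assume that
\begin{equation}\label{H}
\text{some element of $\Gal(\bar\Q/\Q(\mu_p))$ acts on $V$ as $-1$.}
\end{equation}
Let $\iota$ be the prime-to-$p$ part of such an element. It acts as $-1$ on $V$, and fixes all $p$-power roots of all rational numbers. Hence every commutator $[g,\iota]$ acts trivially on $V$ and on these roots. If $\iota$ acts as $-1$ on a $\Z_p[G]$-module, every class in its first cohomology is represented by a cocycle $W$ with $W(\iota)=0$, and then
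\begin{equation}\label{iota}
W([g,\iota])=2W(g)\qquad(g\in G).
\end{equation}

Fix $n\geq1$. Let $\zeta$ be a primitive $p^n$-th root of unity, and put
$$
\Phi=\Q_p(\zeta),\qquad O=\Z_p[\zeta],\qquad\pi=\zeta-1,\qquad e=[\Phi:\Q_p].
$$
The group $G$ acts on $\Phi$ through the cyclotomic character, and diagonally on $V\otimes_{\Q_p}\Phi$. Let $U$ be a $G$-stable $\Phi$-subspace of $V\otimes\Phi$. We call $U$ {\it simple} if it is a minimal non-zero such subspace, and we write $\End(U)$ for the ring of $\Phi$-linear endomorphisms which commute with $G$. By a {\it form} on $U$ we mean a $G$-equivariant $\Q_p$-bilinear map $b:U\times U\to\Q_p(1)$ such that $b(\zeta v,\zeta v')=b(v,v')$.

Put $\chi_m(\sigma)=\zeta^{\kappa_m(\sigma)}$, and let $U(m)$ be the space $U$ with $\sigma$ acting as $\chi_m(\sigma)\sigma$. Every form remains equivariant for this action. If $m$ is not a $p$-th power, then $\Phi(m)$ is the representation $\rho_n$. We write $H^1_f$ for the local and global Selmer groups of Bloch and Kato \cite{BK}.

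\begin{thm}\label{gen}
Assume that $U$ is simple. (i) If $U$ has a non-zero symmetric form, then $H^1_f(\Q,U(m))=0$ for almost all $m$. (ii) If $U$ has a non-zero alternating form, then $H^1_f(\Q,U(m))$ has dimension at most $1$ over $\End(U)$ for almost all $m$.
\end{thm}

We first reduce this to a statement about one lattice. Let $T$ be a $G$-stable $O$-lattice in $U$, and define $T(m)$ as above. The $G$-module $\bar T=T(m)/\pi T(m)$ does not depend on $m$. Let $H$ be the subgroup of $G$ which acts trivially on $\bar T$ and on $\mu_p$. We say that a class in $H^1(\Q,T(m))$ is {\it full} if its image in $H^1(\Q,U(m))$ lies in $H^1_f$, and its reduction modulo $\pi$ restricts to a surjective homomorphism $H\to\bar T$.

\begin{thm}\label{full}
Assume that $U$, not necessarily simple, has a non-zero symmetric form, and let $T$ be a $G$-stable $O$-lattice in $U$. Then, for almost all $m$, there is no full class in $H^1(\Q,T(m))$.
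\end{thm}

\begin{proof}[Proof that Theorem \ref{full} implies Theorem \ref{gen}]
Put $r=1$ in case (i) and $r=2$ in case (ii). Then $U^r$ has a non-zero symmetric form. Indeed, if $a$ is alternating, we may take $a(v_1,v_2')-a(v_2,v_1')$ on $U^2$.

Almost all $m$ are exactly divisible by some prime outside $S_0$, and we consider only these. An element of the inertia group at such a prime acts on $U(m)$ as $\zeta$. Hence the $\Z_p$-algebra of endomorphisms generated by the twisted action of $G$ is the order $\Lambda$ generated by $O$ and the untwisted action.

Suppose that $H^1_f(\Q,U(m))$ contains $r$ classes which are independent over $\End(U)$. Together they are represented by a cocycle $W:G\to U^r(m)$ with $W(\iota)=0$. Let $H_\infty$ be the kernel of the action of $G$ on $U(m)$ and on $\mu_p$, and put $T=W(H_\infty)$. This is a compact $\Lambda$-submodule of $U^r$, and it contains $W(G)$ by \eqref{iota}. If $T$ did not span $U^r$, it would be killed by a non-zero $\Lambda$-linear map $U^r\to U$, contrary to the independence of the classes. So $T$ is a lattice, and $W$ gives a full class in $H^1(\Q,T(m))$.

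By the Jordan-Zassenhaus theorem, the $\Lambda$-lattices in $U^r$ fall into finitely many orbits under the automorphism group of $U^r$. We conclude by applying Theorem \ref{full} to one lattice from each orbit.
\end{proof}

From now until the end of \S5 we fix $U$, $T$ and a non-zero symmetric form $b$ as in Theorem \ref{full}. Let $\fo=\Z_p[t]$, where $t^e=p$, with trivial action of $G$. On $U\otimes_{\Q_p}\Q_p(t)$ consider the operator $u=\pi\otimes t^{-1}$, and define
$$
\cT=\sum_{i\in\Z}\fo\,u^iT,\qquad\bT=\cT/t\cT .
$$
Since $u^e$ is a unit of $O$, an $O$-basis $(v_j)$ of $T$ gives an $\fo$-basis $(u^iv_j)$ of $\cT$, where $0\le i<e$. The lattice $\cT$ is stable under $G$, $O$ and $u^{\pm1}$, and as operators on it
\begin{equation}\label{small}
\zeta^j\equiv1+tju\pmod{t^2},\qquad\sigma u\sigma^{-1}\equiv\omega(\sigma)u\pmod t .
\end{equation}
Moreover $\bT=\bigoplus_{i=0}^{e-1}u^i\bar T$, the operator $u^e$ is a scalar on $\bT$, and $H$ is the kernel of the action of $G$ on $\bT$.

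Extend $b$ bilinearly over $\Q_p(t)$, and let $k_0$ be the integer for which $B=t^{k_0}b$ satisfies $B(\cT,\cT)=\fo(1)$. The reduction $\bar B$ of $B$ is a non-zero symmetric form on $\bT$. The adjoint of $\pi$ is $-\zeta^{-1}\pi$, and so
\begin{equation}\label{adj}
\bar B(uv,v')=-\bar B(v,uv').
\end{equation}
As $B(u^iT,u^jT)\subset t^{k_0-i-j}\Q_p$, the summands $u^i\bar T$ and $u^j\bar T$ are orthogonal unless $i+j\equiv k_0\bmod e$. Let $T^\flat$ be the quotient of $\bar T$ by its intersection with the radical of $\bar B$. It follows that $T^\flat\neq0$, and that, for $k\equiv k_0\bmod e$, the formula
$$
\{v,v'\}=\bar B(u^kv,v')
$$
defines a non-degenerate pairing on $T^\flat$. Up to a scalar it is independent of $k$. We call a pair of homomorphisms $f,f':H\to T^\flat$ {\it degenerate} if
$$
\{f(g),f'(h)\}+\{f'(g),f(h)\}=0\qquad\text{for all }g,h\in H .
$$

\begin{lem}\label{deg}
Assume that $f'$ is surjective. Then the $f$ for which $(f,f')$ is degenerate form a group which does not contain $f'$, and whose order is at most $C_0=|\End_{\F_p}(T^\flat)|$.
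\end{lem}
\begin{proof}
For $f=f'$ the expression above is $2\{f'(g),f'(h)\}$, which is not identically zero. If $(f,f')$ is degenerate and $f'(g)=0$, then $f(g)$ is orthogonal to all of $T^\flat$. Hence $f$ factors through $f'$.
\end{proof}

\section{Alternating sums over a cube}

We call a prime $q\notin S_0$ {\it silent} if its Frobenius acts as $-1$ on $\bT$. Such primes have positive density, because of $\iota$, and they are congruent to $1$ modulo $p$. For a silent prime, local duality and the Euler characteristic formula show that all $H^i(\Q_q,\bT)$ vanish. The same is then true for every successive extension of copies of $\bT$.

Fix integers $\nu\geq2$ and $m_0\geq1$, and let $S$ consist of $S_0$ and the primes dividing $m_0$. A {\it grid} is a product $\cX=\cX_1\times\dots\times\cX_\nu$ of disjoint finite sets of silent primes outside $S$, such that the quotient of any two elements of the same $\cX_i$ is a $p^n$-th power in $\Q_v$ for every $v\in S$. For $x\in\cX$, put $m_x=m_0x_1\cdots x_\nu$. Given $x,x'\in\cX$ and a set $I$ of indices, let $x^I$ be the point obtained from $x$ on replacing $x_i$ by $x_i'$ for $i\in I$. We write $[k]=\{1,\dots,k\}$.

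Let $R$ be the $\fo$-algebra of functions $\cX\to\fo$ generated by those functions of a single coordinate which are constant modulo $t$. It is a local ring, finite over $\fo$, with residue field $\F_p$. Put
$$
D_k=\F_p[y_1,\dots,y_k]/(y_1^2,\dots,y_k^2),\qquad y_J=\prod_{i\in J}y_i .
$$
The next lemma plays the part which the divisibility by $2^k$ of a sum over $2^k$ quadratic twists plays in \cite[\S2]{CKLZ}.

\begin{lem}\label{av}
Let $x,x'\in\cX$ and $k\leq\nu$. For $h\in R$ and $J\subset[k]$, the number
$$
h_J=t^{-|J|}\sum_{I\subset J}(-1)^{|J|-|I|}h(x^I)
$$
lies in $\fo$, and $h\mapsto\sum_J(h_J\bmod t)\,y_J$ is a ring homomorphism $R\to D_k$.
\end{lem}
\begin{proof}
Regard $y_i$ as the function of $I\subset[k]$ which is $t$ if $i\in I$, and $0$ otherwise. Then $y_i^2=ty_i$, so the $y_J$ are a basis of an $\fo$-algebra whose reduction modulo $t$ is $D_k$. The function $I\mapsto h(x^I)$ lies in this algebra when $h$ is one of the generators of $R$, and hence always. By M\"obius inversion its coefficients are the $h_J$.
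\end{proof}

By \eqref{small}, the function $x\mapsto\chi_{m_x}(\sigma)\sigma$ belongs to $\End_\fo(\cT)\otimes R$. So $G$ acts $R$-linearly on $\cT\otimes R$, preserving $B$. For any $R$-algebra $R'$ we obtain a $G$-module $\cT_{R'}=\cT\otimes R'$, and we write $\cT_x$ for the one given by evaluation at $x$. For the homomorphism of Lemma \ref{av}, the action of $\sigma$ on $\cT_{D_k}=\bT\otimes D_k$ is
\begin{equation}\label{act}
\prod_{i=1}^k\bigl(1+y_i\,\kappa_{x_i'/x_i}(\sigma)\,u\bigr)\cdot\sigma .
\end{equation}

This family is constant at each $v\in S$. To see this, fix $x^0\in\cX$. For $q\in\cX_i$, choose a power $\xi_v(q)$ of $\zeta$ such that $\chi_{q/x_i^0}(\sigma)=\sigma\xi_v(q)/\xi_v(q)$ for $\sigma\in G_v$. Multiplication by $\prod_i\xi_v(x_i)$ is then an isomorphism of $R[G_v]$-modules
\begin{equation}\label{triv}
\cT_R\simeq\cT_{x^0}\otimes_\fo R,
\end{equation}
and it preserves $B$. Let $\cL_v\subset H^1(\Q_v,\cT_{x^0})$ be the inverse image of the Bloch-Kato subspace. Using \eqref{triv}, define $\cL_v(R')$ to be the image of $\cL_v\otimes R'$ in $H^1(\Q_v,\cT_{R'})$. By \cite[Proposition 3.8]{BK}, it is isotropic for the cup product defined by $B$.

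Put $\fo_\nu=\fo/t^{\nu+1}$ and $R_\nu=R/t^{\nu+1}R$. Let $\mathfrak L$ be the field generated by $\mu_{p^{\nu+1}}$, by all $p^n$-th roots of $m_0$ and of the primes of the grid, and by the field cut out by $\cT/t^{\nu+1}\cT$. Let $\cA$ be a finite set of further primes which split completely in $\mathfrak L$, and let $\Sigma$ be the union of $S$, $\cA$ and the $\cX_i$. For a finite $R_\nu$-algebra $R'$, define $\Sel(R')$ to be the group of classes in $H^1(G_\Sigma,\cT_{R'})$ which lie in $\cL_v(R')$ for all $v\in S$. No condition is imposed at $\cA$.

\begin{lem}\label{basis}
One can choose $\cA$, and classes $W_1,\dots,W_r\in\Sel(R_\nu)$, so that for every $x\in\cX$ their values at $x$ generate the group $\Sel(\fo_\nu)$ attached to $x$. Moreover $|\cA|$ and $r$ are $O(|S|)$, with a constant depending only on $T$ and $S_0$.
\end{lem}
\begin{proof}
Let $\bT^*=\Hom(\bT,\mu_p)$. The space $H^1(G_S,\bT^*)$ has dimension $O(|S|)$. By \eqref{iota}, a non-zero class in it remains non-zero over $\mathfrak L$. So the Chebotarev theorem gives a set $\cA$ of $O(|S|)$ primes such that no non-zero class is locally trivial at all of them. The same then holds for $H^1(G_\Sigma,\bT^*)$, because the primes of the grid are silent. By Poitou-Tate duality, the first of the maps
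$$
H^2(G_\Sigma,\bT)\to\bigoplus_{v\in\Sigma}H^2(\Q_v,\bT),\qquad H^1(G_\Sigma,\bT)\to\bigoplus_{v\in S}H^1(\Q_v,\bT)
$$
is injective, and the second is surjective.

Let $R'\to R''$ be a surjection of quotients of $R_\nu$ with kernel of order $p$. A class in $\Sel(R'')$ lifts locally at each prime of $\Sigma$. At $v\in S$ it lifts to $\cL_v(R')$ by definition. At $\lambda\in\cA$ the action is trivial and $G_\lambda^{\rm ab}/p^{\nu+1}$ is free over $\Z/p^{\nu+1}$. At the silent primes there is nothing to lift. By the injectivity above, the class lifts globally. By the surjectivity, the lift can be corrected so as to lie in $\Sel(R')$. Hence we can lift a basis of $\Sel(\F_p)$, which has $O(|S|)$ elements, to classes $W_1,\dots,W_r$ in $\Sel(R_\nu)$.

We prove by induction on $j\le\nu+1$ that their values at $x$ generate $\Sel(\fo/t^j)$. After subtracting a combination of them, a given class vanishes modulo $t$. It then comes from a class with coefficients in $\cT_x/t^{j-1}$, by multiplication by $t$. The latter class again satisfies the local conditions, since $H^1(\Q_v,\cT_{x^0})/\cL_v$ is torsion free (see \cite[Lemma 3.7.1]{MR1}). This completes the induction.
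\end{proof}

For $c\in\fo_\nu^r$, put $W_c=\sum c_iW_i$, and let $w_c\in H^1(\Q,\bT)$ be its reduction. For $\lambda\in\cA$, choose a Frobenius element $\Fr_\lambda$ and a generator $\tau_\lambda$ of tame inertia. We normalize $\tau_\lambda$ so that the local invariant of the cup product of a class $W$ with an unramified class $W'$ is $B(W(\tau_\lambda),W'(\Fr_\lambda))$. Define a linear map
$$
M(x):\fo_\nu^r\to(\cT/t^{\nu+1}\cT)^{\cA},\qquad M(x)c=\bigl(W_c(\tau_\lambda)(x)\bigr)_{\lambda\in\cA}.
$$
The entries of this matrix come from $R_\nu$, so Lemma \ref{av} applies to them. For $1\le k\le\nu$, let
$$
C_k(x)=\{c\in\fo_\nu^r:\ M(x)c\equiv0\bmod t^k,\ \ w_c(H)\subset\bar T\}.
$$
For $c$ in this group, let $f_c:H\to T^\flat$ be the homomorphism induced by $w_c$. Given any homomorphism $f:H\to T^\flat$, put
$$
\langle c,f\rangle_{k,x}=\sum_{\lambda\in\cA}\bar B\bigl(t^{-k}(M(x)c)_\lambda,\ f(\Fr_\lambda)\bigr)\in\F_p .
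$$
We always regard $\F_p$ as the subgroup of order $p$ of $\Q_p/\Z_p$.

\begin{lem}\label{test}
Assume that $H^1(\Q,T(m_x))$ contains a full class. Then there is a vector $c'$, lying in $C_k(x)$ for every $k\le\nu$, such that $f_{c'}$ is surjective and $\langle c,f_{c'}\rangle_{k,x}=0$ for all $k\le\nu$ and all $c\in C_k(x)$.
\end{lem}
\begin{proof}
The image of the full class in $H^1(\Q,\cT_x/t^{\nu+1})$ lies in $\Sel(\fo_\nu)$ and is unramified at $\cA$. So it is the value at $x$ of some $W_{c'}$ with $M(x)c'=0$, and $f_{c'}$ is surjective. Its cup product with the value of $W_c$ has invariant zero at every place outside $\cA$. The sum of the invariants at $\cA$ is congruent to $t^k\langle c,f_{c'}\rangle_{k,x}$ modulo $t^{k+1}$, and it vanishes by global reciprocity.
\end{proof}

We now compute the alternating sum of this pairing over a cube. Let $2\le k\le\nu$. Fix $x\in\cX$ and $x_i'\in\cX_i$ for $i<k$, and call the set of points $x^I$ with $I\subset[k-1]$ the {\it face}. Let $c,c'$ belong to $C_k$ at every point of the face. Put $P=\cT_{D_{k-1}}$, and let $W,W'$ be cocycles representing the images of $W_c,W_{c'}$ in $H^1(\Q,P)$. By Lemma \ref{av}, they vanish on each $\tau_\lambda$, since their coefficients there are reductions of multiples of $t^{k-|J|}$ with $|J|<k$. Hence they are cocycles on $G_{\Sigma'}$, where $\Sigma'$ consists of $S$ and the primes $x_i,x_i'$ with $i<k$.

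Let $\beta:P\times P\to\F_p(1)$ be the coefficient of $y_{[k-1]}$ in $B$. By \eqref{small}, the pairing $(v,v')=\beta(uv,v')$ is $G$-invariant with values in $\F_p$. It defines a $2$-cocycle $W\cup W'$. Since $H^2(G_{\Sigma'},\Q_p/\Z_p)=0$ (this is Leopoldt's conjecture for $\Q$; see \cite[10.3.6]{NSW}), there is a cochain $\varepsilon:G_{\Sigma'}\to\Q_p/\Z_p$ with
$$
d\varepsilon=W\cup W'.
$$
At a silent prime $q$ we have $W'=dv_q$ on $G_q$ for a unique $v_q\in P$, and then
$$
\psi_q=\varepsilon+W\cup v_q
$$
is a character of $G_q$. Also $H^2(\Q_p,\F_p)=0$, so on $G_p$ the cochain $\varepsilon$ is the sum of a character and a cochain with values in $\F_p$. We subtract a Dirichlet character from $\varepsilon$ so as to make this character of $G_p$, and the $\psi_q$ for $q\in\Sigma'\setminus S$, unramified. Then $\theta=p\varepsilon$ is a character of $G$ of $p$-power order, which is unramified outside $S\setminus\{p\}$.

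Let $\mathcal H=P\times P\times\Q_p/\Z_p$, with the group law
$$
(v,v',a)(v_1,v_1',a_1)=\bigl(v+v_1,\ v'+v_1',\ a+a_1-(v,v_1')\bigr).
$$
If $\Gamma$ is the image of $G$ in the automorphism group of $P$, then
\begin{equation}\label{heis}
\sigma\mapsto\bigl((W(\sigma),W'(\sigma),\varepsilon(\sigma)),\sigma\bigr)
\end{equation}
is a homomorphism $G\to\mathcal H\rtimes\Gamma$. Suppose that $\sigma$ acts as $-1$ on $\bT$. Then $\sigma-1$ is invertible on $P$, and so the image of $\sigma$ is conjugate under $\mathcal H$ to a unique element of the shape $((0,0,\phi(\sigma)),\sigma)$. This defines a class function $\phi$ on the set of such $\sigma$. Conjugating by $(0,v_q,0)$, and then by an element $(v,0,0)$, we find that $\phi(\Fr_q)=\psi_q(\Fr_q)$ for every silent $q\notin\Sigma'$. Note that $\theta$ and $\phi$ have been chosen in terms of $c$, $c'$ and the face alone.

\begin{prop}\label{cube}
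Let $x_k'\in\cX_k$, and assume that $c\in C_k(x^I)$ for all $I\subset[k]$. Then
$$
\sum_{I\subset[k]}(-1)^{|I|}\langle c,f_{c'}\rangle_{k,x^I}=\pm\bigl(\phi(\Fr_{x_k'})-\phi(\Fr_{x_k})\bigr)+\mu(\theta,x_k,x_k'),
$$
where the sign depends only on $k$, and the function $\mu$ depends only on the grid and on $k$.
\end{prop}
\begin{proof}
Put $\kappa=\kappa_{x_k'/x_k}$, and represent the image of $W_c$ in $\Sel(D_k)$ by a cocycle $W+y_kZ$. By \eqref{act} we have $dZ=-\kappa\cup W$, for the equivariant pairing $\Z_p(1)\times P\to P$ given by $(j,v)\mapsto juv$. Hence
$$
\Theta=Z\cup_\beta W'-\kappa\cup\varepsilon
$$
is a $2$-cocycle with values in $\Q_p/\Z_p(1)$. The sum of its local invariants is zero, and we compute them in turn.

At $\lambda\in\cA$, the second term of $\Theta$ is an unramified cocycle. By Lemma \ref{av},
$$
Z(\tau_\lambda)=y_{[k-1]}\cdot t^{-k}\sum_{I\subset[k]}(-1)^{k-|I|}(M(x^I)c)_\lambda .
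$$
So the invariants at $\cA$ add up to $(-1)^k$ times the left hand side of the proposition.

At $v\in S$, write $\xi_v(x_k')/\xi_v(x_k)=\zeta^j$ with $j\in\Z_p(1)$. On $G_v$ we have $\kappa=dj+p^n\kappa'$, for a cocycle $\kappa'$ which depends only on $v$, $x_k$ and $x_k'$. The trivialization \eqref{triv} of $\cT_{D_k}$ is that of $P$ multiplied by $1+y_kju$. Therefore $Z_v=Z+j\cup W$ is a cocycle whose class lies in $\cL_v(D_{k-1})$. Now
$$
\Theta=Z_v\cup_\beta W'-d(j\cup\varepsilon)-\kappa'\cup p^{n-1}\theta
$$
on $G_v$. The first term has invariant zero by isotropy. So $\inv_v\Theta$ depends only on $v$, $\theta$, $x_k$ and $x_k'$.

At a prime $q$ of the grid, we have $d(Z\cup_\beta v_q)=-\kappa\cup W\cup v_q-Z\cup_\beta W'$. Thus $\Theta$ is cohomologous to $-\kappa\cup\psi_q$ on $G_q$. The character $\psi_q$ is unramified. By local class field theory, the invariant is $\ord_q(x_k'/x_k)\psi_q(\Fr_q)$, up to a universal sign.

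At all other primes $\Theta$ is unramified, and the real place contributes nothing because $p$ is odd. The proposition follows.
\end{proof}

\section{Equidistribution}

In this section $\nu$ is fixed, $X$ tends to infinity, and implied constants may depend on $\nu$, $T$ and $S_0$. Put $Y_0=\exp((\log X)^{1/3})$. Let $Q_1,\dots,Q_\nu$ be the sets of all silent primes in $\nu$ disjoint intervals
\begin{equation}\label{int}
(Y_i,(1+1/\nu)Y_i]\subset[Y_0,\exp((\log X)^{1/2})].
\end{equation}
Then $|Q_i|\gg Y_i/\log Y_i$. Put $Q=Q_1\times\dots\times Q_\nu$ and $X_0=X/(Y_1\cdots Y_\nu)$.

Suppose that $m_0$ has no prime factor in any $Q_i$. Sorting primes by their classes modulo $p^n$-th powers in $\prod_{v\in S}\Z_v^\times$, we split $Q$ into at most $p^{n\nu|S|}$ grids. On each of them we make the choices of \S3. A {\it cell of level $k$} is a non-empty set consisting of all points of one grid at which $M(x)\bmod t^k$ takes a given value. The group $C_k(x)$ is constant on such a cell $\cC$, and we denote it by $C_k(\cC)$. We write $\ee(a)=\exp(2\pi ia)$ for $a\in\Q_p/\Z_p\subset\Q/\Z$.

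\begin{prop}\label{eq}
For all but $o(X_0)$ of the integers $m_0\le X_0$, uniformly in the intervals \eqref{int}, the following assertions hold. The integer $m_0$ has no prime factor in any $Q_i$, and $|S|\ll(\log\log X)^3$. If $2\le k\le\nu$ and $k\equiv k_0\bmod e$, if $\cC$ is a cell of level $k$, and if $c,c'\in C_k(\cC)$ are such that $(f_c,f_{c'})$ is not degenerate, then
$$
\Bigl|\sum_{x\in\cC}\ee(\langle c,f_{c'}\rangle_{k,x})\Bigr|\le|Q|\exp(-(\log X)^{1/7}).
$$
\end{prop}

The proof needs three ingredients. The first is the following weak form of the main theorem of \cite{LS} on the Chebotarev density theorem.

\begin{thm}[Lemke Oliver and Smith]\label{LS}
Let $d\geq2$ and $\epsilon>0$. There are constants $a_1,a_2>0$, and a set of exceptional number fields containing $O_{d,\epsilon}(\Delta^\epsilon)$ fields of absolute discriminant at most $\Delta$, with the following property. Let $L\neq\Q$ be a Galois extension of $\Q$ of degree at most $d$ and absolute discriminant $\Delta_L$, which is not exceptional. Then every faithful irreducible character $\chi$ of $\Gal(L/\Q)$ satisfies
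$$
\Bigl|\sum_{q\le Y}\chi(\Fr_q)\Bigr|\ll_{d,\epsilon}Y\exp(-a_1\sqrt{\log Y})\qquad\text{for all }Y\geq(\log\Delta_L)^{a_2}.
$$
\end{thm}

The second is a pair of standard consequences of repeated use of the Cauchy-Schwarz inequality (see \cite{BNS}). Write $\E$ for an average, and $\mathfrak c$ for complex conjugation. Let $F,b_1,\dots,b_k$ be functions bounded by $1$ on a product of $k$ finite sets, with $b_i$ independent of the $i$-th variable. Then
\begin{equation}\label{box1}
|\E F|^{2^k}\le\E_{x,x'}\prod_{I\subset[k]}\mathfrak c^{|I|}F(x^I),
\end{equation}
\begin{equation}\label{box2}
|\E\,Fb_1\cdots b_k|^{2^{k-1}}\le\E_{x',x''}\Bigl|\E_q\prod_{J\subset[k-1]}\mathfrak c^{|J|}F(x_J,q)\Bigr| .
\end{equation}
In \eqref{box2}, $x'$ and $x''$ run over the product of the first $k-1$ sets, and $q$ runs over the last. The point $x_J$ has coordinates $x_i''$ for $i\in J$ and $x_i'$ for $i\notin J$.

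The third ingredient shows that the functions $\phi$ of different faces cannot cancel.

\begin{lem}\label{osc}
Let $k,\cC,c,c'$ be as in Proposition \ref{eq}. Let $x\in\cC$, and let $x_i,x_i',x_i''$ be distinct for each $i<k$. Assume that, for every $J\subset[k-1]$, the face determined by $x$ and $x_J$ lies in $\cC$, and that all these faces have the same character $\theta$. Let $\phi_J$ be their class functions, and define
$$
\Psi(\sigma)=\ee\Bigl(\sum_J(-1)^{|J|}\phi_J(\sig{}ma)\Bigr)
$$
if $\sigma$ acts as $-1$ on $\bT$, and $\Psi(\sigma)=0$ otherwise. Then $\Psi$ is a class function on the Galois group of a field whose degree is bounded in terms of $T$ and $\nu$, and which is unramified outside $S$ and the primes $x_i,x_i',x_i''$ with $i<k$. Every irreducible character occurring in $\Psi$ is ramified at $x_1'$.
\end{lem}
\begin{proof}
Attach a subscript $J$ to the objects belonging to the face $J$. Since $k\ge2$, the cochain $\sum(-1)^{|J|}\varepsilon_J$ is killed by $p$. Consider the $\sigma$ which act trivially on every $P_J$, and on which this cochain and all the $W_J,W_J'$ vanish. They form a normal subgroup of bounded index, and $\Psi$ factors through the quotient. This proves the first assertion.

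Write $f=f_c$ and $f'=f_{c'}$, and choose $g_0,h\in H$ with
$$
a=\{f(g_0),f'(h)\}+\{f'(g_0),f(h)\}\neq0 .
$$
Replacing $g_0$ and $h$ by $[g_0,\iota]$ and $[h,\iota]$ multiplies $a$ by $4$. So we may assume that they act trivially on every $P_J$. For $i<k$, let $\tau_i$ be an element of an inertia group at $x_i'$ with $\kappa_{x_i'}(\tau_i)=1$. By \eqref{act}, it acts on $P_J$ as $1+y_iu$ if $i\notin J$, and trivially if $i\in J$. Put
$$
g=[\tau_1,[\tau_2,\dots,[\tau_{k-1},g_0]\dots]],\qquad z=[g,h].
$$
Then $W_J(g)=\prod_i(\tau_i-1)W_J(g_0)$. This is $0$ for $J\ne\emptyset$, and is $y_{[k-1]}u^{k-1}w_c(g_0)$ for $J=\emptyset$. The same holds for $W_J'$, with $c'$ in place of $c$. Under \eqref{heis}, the element $z$ maps to the central element with last coordinate
$$
-(W_J(g),W_J'(h))+(W_J(h),W_J'(g)).
$$
This vanishes for $J\neq\emptyset$. For $J=\emptyset$ it equals $-a$, by \eqref{adj} and the symmetry of $\bar B$. Hence $\Psi(\sigma z)=\ee(-a)\Psi(\sigma)$ for all $\sigma$, and no character with $z$ in its kernel occurs in $\Psi$. But a character which is unramified at $x_1'$ has $\tau_1$, and therefore $z$, in its kernel.
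\end{proof}

\begin{proof}[Proof of Proposition \ref{eq}]
We begin by discarding three sets of $m_0$. The first consists of those with a prime factor in some $Q_i$. It has $o(X_0)$ elements, since $\sum_{q\in Q_i}1/q=o(1)$.

For the second, note that the sum of $1/\ell$ over the primes $\ell\le X$ with $\ell\equiv1\bmod p^j$ is $O(\min(\log\log X,\,p^{-j}\log X))$. So the mean value of $\sum_{\ell|m_0}(1+\ord_p(\ell-1))$ is $O((\log\log X)^2)$. We discard the $m_0$ for which this sum exceeds $(\log\log X)^3$. This gives the bound for $|S|$. It also shows that the number $N_\theta$ of characters of $p$-power order unramified outside $S\setminus\{p\}$ is at most $\exp(O((\log\log X)^3))$.

For the third, let $d$ be the bound for the degree in Lemma \ref{osc}, and apply Theorem \ref{LS} with $\epsilon=1/(4d)$. For a Galois field $L$ of degree at most $d$, let $\mathfrak r(L)$ be the product of its ramified primes outside $S_0$. Then $\Delta_L\ll\mathfrak r(L)^d$, so the number of exceptional $L$ with $\mathfrak r(L)\le Y$ is $O(Y^{1/4})$. Call a triple $(x,x',x'')\in Q^3$ {\it bad} for $m_0$ if there is an exceptional $L$ such that $\mathfrak r(L)\geq Y_0$ and $\mathfrak r(L)$ divides $m_0\prod_ix_ix_i'x_i''$.

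Choose $m_0\le X_0$ and the triple uniformly at random. For a given $L$, write $\mathfrak r(L)=\mathfrak r_0\mathfrak r_1$, where $\mathfrak r_1$ is made up of the primes lying in the $Q_i$. If $m_0$ is not in our first set, the divisibility forces $\mathfrak r_0\mid m_0$ and $\mathfrak r_1\mid\prod x_ix_i'x_i''$. These independent events have probabilities at most $\mathfrak r_0^{-1}$ and $\mathfrak r_1^{-1/2}$. The sum of $\mathfrak r(L)^{-1/2}$ over the exceptional $L$ with $\mathfrak r(L)\ge Y_0$ is $O(Y_0^{-1/4})$. After discarding $o(X_0)$ further values of $m_0$, we may therefore assume that the proportion of bad triples is at most $Y_0^{-1/8}$.

Now define $F(x)=\ee(\langle c,f_{c'}\rangle_{k,x})$ on $\cC$, and $F(x)=0$ on the rest of $Q$. We apply \eqref{box1} in the first $k$ variables, and then Jensen's inequality in the others. This bounds $|\E F|^{2^k}$ by the average over $x\in Q$ of
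$$
\Omega(x)=\E_{x_1',\dots,x_k'}\prod_{I\subset[k]}\mathfrak c^{|I|}F(x^I).
$$
The product is zero unless all the vertices $x^I$ lie in $\cC$, and in that case it is given by Proposition \ref{cube}. By Lemma \ref{av},
$$
\sum_{I\subset[k]}(-1)^{|I|}M(x^I)\equiv0\pmod{t^k}.
$$
So the vertex $x^{[k]}$ lies in $\cC$ as soon as all the others do. Each of the others is independent of some $x_i'$. Thus, for fixed $x$, the indicator function of the event that all vertices lie in $\cC$ is a product $b_1\cdots b_k$, with $b_i$ independent of $x_i'$.

We split $\Omega(x)$ into $N_\theta$ parts, according to the character $\theta$ of the face. Once $\theta$ is fixed, the term $\phi(\Fr_{x_k})$ in Proposition \ref{cube} is independent of $x_k'$, and the term $\mu(\theta,x_k,x_k')$ is independent of $x_1'$. These terms can be absorbed into $b_k$ and $b_1$. Each part therefore has the shape $\E\,F_\theta b_1\cdots b_k$. Here $F_\theta(x_1',\dots,x_k')$ is $\ee(\pm\phi(\Fr_{x_k'}))$ if the face lies in $\cC$ and has character $\theta$, and is $0$ otherwise. This definition makes sense for every $x_k'\in Q_k$.

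Apply \eqref{box2} to $F_\theta$. We bound the inner average by $1$ if the triple is bad, or if $x_i,x_i',x_i''$ fail to be distinct for some $i$. This happens for a proportion $O(Y_0^{-1/8})$ of the triples. For the other triples, the absolute value of the inner average is either $0$ or
\begin{equation}\label{inner}
\bigl|\E_{q\in Q_k}\Psi(\Fr_q)\bigr|,
\end{equation}
with $\Psi$ as in Lemma \ref{osc}.

Expand $\Psi$ into irreducible characters. There are boundedly many, with coefficients of absolute value at most $1$. Each is a faithful character of a field $L$ which is ramified at $x_1'$. Since the triple is not bad, $L$ is not exceptional. Moreover $\log\Delta_L\ll\log X$, and $\Psi(\Fr_q)=0$ unless $q$ is silent. So Theorem \ref{LS}, applied at the two ends of the $k$-th interval, shows that \eqref{inner} is $O(\exp(-\frac12a_1(\log X)^{1/6}))$. Averaging over $x$ and using Jensen's inequality again, we obtain
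$$
|\E F|^{2^k}\ll N_\theta\exp\bigl(-2^{-k}a_1(\log X)^{1/6}\bigr).
$$
For large $X$ this gives the required estimate.
\end{proof}

\section{Induction on the level}

We can now prove Theorem \ref{full}. Let $\mathcal B$ be the set of positive integers $m$ for which $H^1(\Q,T(m))$ contains a full class. Fix an integer $J\geq1$. Choose levels
$$
2\le k_1<k_2<\dots<k_J,
$$
all congruent to $k_0$ modulo $e$, and take $\nu=k_J$. The constant $C_0$ of Lemma \ref{deg} does not depend on $J$.

\begin{prop}\label{ind}
Uniformly in the intervals \eqref{int}, the proportion of the pairs $(m_0,x)$, with $m_0\le X_0$ and $x\in Q$, for which $m_x\in\mathcal B$ is at most $C_0p^{1-J}+o(1)$.
\end{prop}
\begin{proof}
It suffices to prove this for each fixed $m_0$ satisfying the conclusions of Proposition \ref{eq}. For $x\in Q$ and $1\le j\le J$, let $\cF_j(x)$ be the set of surjective homomorphisms $f:H\to T^\flat$ with the following two properties for each $k\in\{k_1,\dots,k_j\}$:
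\begin{itemize}
\item[(a)] $f=f_{c'}$ for some $c'\in C_k(x)$;
\item[(b)] $\langle c,f\rangle_{k,x}=0$ for all $c\in C_k(x)$.
\end{itemize}
By Lemma \ref{test}, the set $\cF_J(x)$ is not empty when $m_x\in\mathcal B$. We show by induction on $j$ that
\begin{equation}\label{mean}
\E_{x\in Q}|\cF_j(x)|\le C_0p^{1-j}+o(1).
\end{equation}

Put $k=k_j$, let $\cC$ be a cell of level $k$, and let $\mathcal N$ be the group of all $f_c$ with $c\in C_k(\cC)$. Let $f\in\mathcal N$ be surjective. Since $\langle c,f\rangle_{k,x}$ is additive in $c$, the number of $x\in\cC$ at which (b) holds is
$$
\E_{c\in C_k(\cC)}\sum_{x\in\cC}\ee(\langle c,f\rangle_{k,x}).
$$
By Lemma \ref{deg}, the proportion of $c$ for which $(f_c,f)$ is degenerate is at most $1/p$, and also at most $C_0/|\mathcal N|$. Proposition \ref{eq} applies to all the other $c$. So this number is at most
\begin{equation}\label{step}
\min\Bigl(\frac1p,\frac{C_0}{|\mathcal N|}\Bigr)|\cC|+|Q|\exp(-(\log X)^{1/7}).
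\end{equation}
By Lemma \ref{basis}, the total number of pairs $(\cC,f)$ is at most $\exp(O(|S|^2))$, and $|S|^2\ll(\log\log X)^6$. Hence the last terms in \eqref{step} add up to $o(|Q|)$.

For $j=1$ we sum the bound $C_0|\cC|/|\mathcal N|$ over the surjective $f\in\mathcal N$, and then over the cells. This gives \eqref{mean}. For $j>1$, the set $\cF_{j-1}(x)$ depends only on the grid and on $M(x)$ modulo $t^{k_{j-1}+1}$. It is therefore constant on $\cC$. Summing the bound $|\cC|/p$ over its members lying in $\mathcal N$, and then over the cells, we get
$$
\E|\cF_j(x)|\le\frac1p\,\E|\cF_{j-1}(x)|+o(1).
$$
This proves \eqref{mean}, and with it the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
Consider the intervals $((1+1/\nu)^l,(1+1/\nu)^{l+1}]$ which lie in the range \eqref{int}. For $1\le i\le\nu$, let $\mathcal P_i$ be the set of silent primes in those intervals with $l\equiv i\bmod\nu$. Put $\Lambda_i=\sum_{q\in\mathcal P_i}1/q$, so that $\Lambda_i\gg\log\log X$. Let $n_i(m)$ be the number of prime divisors of $m$ in $\mathcal P_i$. By the Tur\'an-Kubilius inequality, all but $o(X)$ of the $m\le X$ satisfy $n_i(m)\geq(1-1/(2\nu))\Lambda_i$ for every $i$. Hence
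$$
|\mathcal B\cap[1,X]|\le o(X)+\frac2{\Lambda_1\cdots\Lambda_\nu}\sum_{m\in\mathcal B,\ m\le X}n_1(m)\cdots n_\nu(m).
$$
The last sum counts the pairs $(m_0,x)$ with $x\in\prod\mathcal P_i$, $m_x\le X$ and $m_x\in\mathcal B$. Split $\prod\mathcal P_i$ into boxes $Q$ as in \S4. The condition $m_x\le X$ implies $m_0\le X_0$. So Proposition \ref{ind} bounds the sum by
$$
(C_0p^{1-J}+o(1))\sum_QX_0|Q|\le(C_0p^{1-J}+o(1))\,X(1+1/\nu)^\nu\Lambda_1\cdots\Lambda_\nu .
$$
Thus $\mathcal B$ has upper density at most $6C_0p^{1-J}$. As $J$ is arbitrary, $\mathcal B$ has density zero.
\end{proof}

\section{Ranks and root numbers}

We return to the fields $K_n$, $L_n$ and $F_n$ of the Introduction. For an abelian variety $A$ over $\Q$, we define $s(A/L)$ in the same way as for an elliptic curve.

\begin{thm}\label{ab}
Let $A$ be an abelian variety over $\Q$, let $p$ be an odd prime, and let $n\geq1$. Assume that (i) some element of $G$ acts as $-1$ on $A[p]$, and (ii) the ring of endomorphisms of $A$ over $K_n$ is $\Z$. Then, for almost all $m$, each of the numbers
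$$
d_j=s(A/L_j)-s(A/L_{j-1})\qquad(1\le j\le n)
$$
is $0$ or $1$, and
$$
s(A/F_n)=s(A/K_n)+\sum_{j=1}^np^{j-1}(p-1)d_j .
$$
\end{thm}
\begin{proof}
Let $V=V_p(A)$, with the alternating pairing into $\Q_p(1)$ given by a polarization. Suppose that $\sigma$ acts as $-1$ on $A[p]$. Its cyclotomic character is the product of two of its eigenvalues on $V$, so $\sigma$ fixes $\mu_p$. Its prime-to-$p$ part acts as $-1$ on $V$. Thus \eqref{H} holds for $V$, and also for $V\otimes\Q_p[\Gal(K_n/\Q)]$.

We may assume that $m$ is exactly divisible by a prime $q\ne p$ of good reduction. Then $F_n/K_n$ is totally ramified above $q$, while $V$ is unramified there. So the absolute Galois groups of $K_n$ and $F_n$ have the same image on $V$. By (ii) and Faltings' theorem \cite{Fa}, this image is absolutely irreducible. Consequently $V\otimes\tau$ is irreducible for every irreducible representation $\tau$ of $\Gal(F_n/\Q)$ over $\bar\Q_p$, and distinct $\tau$ give distinct representations.

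Put $s(\tau)=\dim H^1_f(\Q,V\otimes\tau)$. By \cite{BK} and Shapiro's lemma,
$$
d_j=s(\rho_j),\qquad s(A/F_n)=\sum_\tau s(\tau)\dim\tau .
$$
The group $\Gal(F_n/\Q)$ is $\Z/p^n\rtimes(\Z/p^n)^\times$. Its characters contribute $s(A/K_n)$ to the sum. Its other irreducible representations are the $\rho_j$ with $1\le j\le n$, and the $\rho_j\otimes\psi$, where $\psi$ is a character of $\Gal(K_n/\Q)$ of $p$-power order which is non-trivial on $\Gal(K_n/K_j)$.

We now use Theorem \ref{gen} with $j$ in place of $n$. The space $U=V\otimes\Phi$ is simple, with $\End(U)=\Q_p$ and $U(m)=V\otimes\rho_j$. The product of the pairing on $V$ with ${\rm Tr}_{\Phi/\Q_p}(a\bar a')$, where $\bar\zeta=\zeta^{-1}$, is a non-zero alternating form on $U$. Hence $s(\rho_j)\le1$ for almost all $m$.

Next let $\tau=\rho_j\otimes\psi$. Take a simple summand $U$ of $V\otimes\Q_p[\Gal(K_n/\Q)]\otimes\Phi$ such that $U(m)\otimes\bar\Q_p$ contains $V\otimes\tau$. The dual of $\tau$ is $\tau^\vee=\rho_j\otimes\psi^{-1}$, which is conjugate to $\tau$ over $\Q_p$ but not isomorphic to it. So $U(m)\otimes\bar\Q_p$ has $(V\otimes\tau)\oplus(V\otimes\tau^\vee)$ as a direct summand. This summand carries a hyperbolic symmetric pairing into $\bar\Q_p(1)$. The space of equivariant symmetric pairings is defined over $\Q_p$, so $U(m)$ has a non-zero one. It is invariant under $\zeta$, because inertia at $q$ acts through $\zeta$, and it is thus a form on $U$. Hence $s(\tau)=0$ for almost all $m$, and the theorem follows.
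\end{proof}

\begin{cor}\label{ell}
Let $E$ be an elliptic curve over $\Q$, and let $p$ be an odd prime. Assume that $[\Q(E[p]):\Q(\mu_p)]$ is even, and that $E$ does not have complex multiplication by an order of $\Q(\sqrt{-p})$. Then, for every $n\geq1$, the formulae \eqref{main} hold for almost all $m$.
\end{cor}
\begin{proof}
The only element of order $2$ in ${\rm SL}_2(\F_p)$ is $-1$. The only imaginary quadratic field which can lie in $K_n$ is $\Q(\sqrt{-p})$. So Theorem \ref{ab} applies. T. and V. Dokchitser \cite{DD} proved the $p$-parity conjecture for the twist of an elliptic curve over $\Q$ by any orthogonal representation of $\Gal(F/\Q)$, when $p$ is odd and $F$ is a $p$-extension of an abelian field which is Galois over $\Q$. With $F=F_n$, this gives $(-1)^{d_j}=w(E,\rho_j)$. Hence $d_j=\delta_j$ whenever $d_j\le1$.
\end{proof}

The assumption on complex multiplication is a natural one. If $j(E)=0$ and $p=3$, then $V_3(E)\otimes\rho_1$ is the sum of the Tate modules of two cubic twists of $E$, each with a root number of its own.

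The result takes a very simple shape when $pm$ is prime to the conductor $N$ of $E$. For a self-dual Artin representation $\tau$ of conductor prime to $N$, one has (see \cite{Do})
$$
w(E,\tau)=w(E)^{\dim\tau}(-1)^{\dim\tau^-}(\det\tau)(N),
$$
where $\tau^-$ is the $(-1)$-eigenspace of complex conjugation. The dimension of $\rho_j$ is even and is twice that of $\rho_j^-$, and $\det\rho_j$ is the quadratic character modulo $p$. Thus $w(E,\rho_j)=\left(\frac{-N}p\right)$ for all $j\ge1$, and we obtain the following corollary.

\begin{cor}\label{coprime}
Let $E$ and $p$ be as in Corollary \ref{ell}, with $p\nmid N$, and let $n\geq1$. For almost all $m$ prime to $N$, the following assertions hold. If $-N$ is a square modulo $p$, then $E(L_n)$ has the same rank as $E(\Q)$, and $E(F_n)$ has the same rank as $E(K_n)$. If $-N$ is not a square modulo $p$, then
$$
s(E/L_n)=s(E/\Q)+n,\qquad s(E/F_n)=s(E/K_n)+p^n-1 .
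$$
\end{cor}

As an illustration, take the curve
$$
y^2+y=x^3-x^2
$$
of conductor $11$. It has $s(E/\Q)=0$, and its Galois representation modulo $p$ is surjective for every $p\neq5$ (see \cite{Se}). Since $-11$ is a square modulo $3$, the group $E(\Q(m^{1/3^n}))$ is finite for almost all $m$ prime to $11$. Since $-11$ is not a square modulo $7$, the $7^\infty$-Selmer group of $E$ over $\Q(m^{1/7^n})$ has corank exactly $n$ for almost all such $m$. The prime $p=5$, for which the curve has a rational point of order $p$, is not covered by our results.

\medskip\noindent{\footnotesize {\it Corrections.} In the Introduction, the condition ``$j(E)\ne0$'' for $p=3$ should read ``$E$ is not isogenous to a curve with $j=0$''. In the display of Lemma \ref{osc}, the argument of $\phi_J$ is $\sigma$.}

\end{document}
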